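# Conformal invariance of planar belt explorers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa>2$ other than $4$, we define a growth process on the square grid and prove that its scaling limit is chordal $\mathrm{SLE}_\kappa$. The transition probabilities come from a random walk that is absorbed on one side of the growing set and carried along the other side at speed $-\cot(4\pi/\kappa)$. The Loewner driving functions and the complementary domains converge. If $\kappa<4$ or $\kappa\ge 8$, the explored sets also converge in the Hausdorff metric. Together with loop-erased random walk and the harmonic explorer, this gives a lattice model for every $\kappa\ge2$, including the whole range $\kappa>8$.

## 1 Introduction

### 1.1 Motivation from statistical physics

The Schramm–Loewner evolution $\mathrm{SLE}_\kappa$ [Sch] exists for every $\kappa\ge0$. The classical critical lattice models account, even conjecturally, only for $2\le\kappa\le8$. It is natural to ask whether the other members of the family, in particular the space-filling curves with $\kappa>8$, are also scaling limits of lattice models.

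One can always round an SLE path to a grid, or drive Loewner's equation with a random walk. The question is therefore about rules stated purely in lattice terms. For such a rule, conformal invariance and the value of $\kappa$ have to be proved.

### 1.2 Recent progress

Lawler, Schramm and Werner [LSW] proved convergence for loop-erased random walk ($\kappa=2$) and for the Peano curve of the uniform spanning tree ($\kappa=8$). Other known cases are percolation ($\kappa=6$, [Sm]), the harmonic explorer and the discrete Gaussian free field ($\kappa=4$, [SS1, SS2]), and the Ising model ($\kappa=3,16/3$, [CDHKS]). Boundaries of random walk loop soup clusters converge to conformal loop ensembles with $8/3<\kappa\le4$ [BCL, Lu]. Recent preprints introduce further relatives of loop-erased walk [Cai] and announce the convergence of half-plane double dimers [OAI].

For $\kappa>8$ much less is known. Kenyon, Miller, Sheffield and Wilson [KMSW1] conjectured such limits for Peano curves of the six-vertex model. On random planar maps, convergence has been proved for some $\kappa>8$ in the peanosphere sense, which does not involve an embedding in the plane [KMSW2, GKMW]. We know of no planar lattice model that has previously been proved to converge to $\mathrm{SLE}_\kappa$ for any $\kappa>8$. Growth rules with a continuous parameter were proposed, with conjectural SLE limits, by Lawler on the lattice [La2] and by Higgs off the lattice [Hi].

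### 1.3 The explorers defined

Fix $\kappa\in(2,4)\cup(4,\infty)$ and set
$$p:=1-4/\kappa,\qquad J:=\cot(\pi p)=-\cot(4\pi/\kappa).$$
Thus $0<|p|<1$. Let $D$ be a Jordan domain whose boundary is a finite union of edges of $\mathbb Z^2$. Let $z_0,z_\infty\in\partial D$ be distinct, with $z_\infty$ not a corner of $D$. The mesh is $\delta=1/N$, where $N$ is a large integer.

A *cell* is a closed face of $\delta\mathbb Z^2$. A *polyomino* is a finite set $V$ of cells whose union is the closure of a Jordan domain $D_V$. Its *sides* are the grid edges on $\partial D_V$. The cell of $V$ containing a side $s$ is denoted $x(s)$. Let $V_0$ be the polyomino with $D_{V_0}=D$, and fix sides $a_0\ni z_0$ and $b\ni z_\infty$.

A *state* is a pair $(V,a)$, where $V\subset V_0$ is a polyomino having $b$ as a side and $a\ne b$ is another side, called the *mark*. The sides met strictly between $a$ and $b$, going clockwise from $a$, are the *left* sides. The remaining sides other than $a,b$ are the *right* sides. Cells and sides together are called *nodes*.

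The *belt walk* of a state is the following continuous-time Markov chain on its nodes.

- From a cell, it crosses each of the four edges at rate $1$. It arrives at the neighboring cell or, if the edge is a side, at that side.
- From a left side $s$, it jumps to $x(s)$ at rate $1$, and to $s^+$ at rate $|J|$. Here $s^+$ is the next side clockwise if $J\ge0$, and the next side counterclockwise if $J<0$.
- The sides $a$ and $b$ and all right sides are absorbing.

The left boundary thus acts as a conveyor belt. The *observable* of the state is the function on nodes
$$
M(y):=\begin{cases}\mathbf P_y[\text{absorbed at }b],&\kappa>4,\\[2pt]
\mathbf P_y[\text{absorbed at }a]\,\big/\,\mathbf P_{x(b)}[\text{absorbed at }a],&\kappa<4.\end{cases}
$$

To *dig* means to remove the cell $x(a)$ and to discard the cells thereby disconnected from $x(b)$. The *belt explorer* is a Markov chain $(V_n,a_n)$ started at $(V_0,a_0)$. If $\kappa>4$, each step either digs or moves the mark to an adjacent side. If $\kappa<4$, each step digs and then marks a side touching the dug cell. The probabilities, given in (3.1) and (3.2), are chosen to make $M$ a martingale. The explorer stops when the mark comes within distance $5\delta$ of $b$.

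### 1.4 The main results

Fix a conformal map $\varphi:D\to\mathbb H$ with $\varphi(z_0)=0$ and $\varphi(z_\infty)=\infty$. Put $K_n:=\mathbb H\setminus\varphi(D_{V_n})$. Let $g_n:\mathbb H\setminus K_n\to\mathbb H$ be the conformal map with
$$g_n(w)=w+2t_n/w+O(|w|^{-2})\qquad(w\to\infty).$$
Let $W_n\in\mathbb R$ be the image of the midpoint of $a_n$ under $g_n\circ\varphi$.

**Theorem 1.1 (Explorer scaling limit).** *Let $T>0$. As $\delta\to0$, the probability that the explorer stops before $t_n$ exceeds $T$ tends to zero. The explorer can be coupled with a standard Brownian motion $B$ so that*
$$\max_{n:\,t_n\le T}\Big(|W_n-B(\kappa t_n)|+(t_{n+1}-t_n)\Big)\longrightarrow0\quad\text{in probability}.\tag{1.1}$$

Write $n(t):=\max\{n:t_n\le t\}$.

**Corollary 1.2 (Geometric convergence).** *Along any sequence $\delta\to0$, the explorers can be coupled with a chordal $\mathrm{SLE}_\kappa$, with maps $\tilde g_t$, hulls $\tilde K_t$ and path $\gamma$, so that almost surely the following hold for every $t$.*

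1. *The maps $g_{n(t)}$ converge to $\tilde g_t$ locally uniformly on $\mathbb H\setminus\tilde K_t$, and $\mathbb H\setminus K_{n(t)}\to\mathbb H\setminus\tilde K_t$ in the Carathéodory sense.*
2. *If $\kappa<4$ or $\kappa\ge8$, the union of $\partial D$ with the cells dug up to step $n(t)$ converges in the Hausdorff metric to $\partial D\cup\varphi^{-1}(\gamma[0,t])$.*

In particular, the limit is conformally invariant. For $\kappa=8$, the explorer reveals a uniform spanning tree along its Peano curve. For $2<\kappa\le8/3$, the dug cells form a self-avoiding walk. The case $\kappa=8/3$ has $J=0$, so its rule involves only simple random walk that is reflected on the left and absorbed on the right.

We do not prove convergence of paths in the uniform metric, and we do not treat $\kappa<2$. Like the harmonic explorer, our models are growth rules rather than Gibbs measures. The conjectures of [KMSW1] are not addressed.

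### 1.5 Comments on the proof

We follow the method of [LSW]. An exact discrete martingale is estimated in terms of conformal geometry, uniformly over rough domains. Evaluating it at two points gives the mean and variance of the increments of the driving function. Skorokhod embedding then identifies the limit.

Two further ideas are borrowed. Choosing a growth rule so that a discrete harmonic function becomes a martingale is due to Schramm and Sheffield [SS1]. The local martingale $(\tilde g_t-B(\kappa t))^{1-4/\kappa}$ of $\mathrm{SLE}_\kappa$ is well known, and its connection with oblique reflection was developed by Dubédat [Du1, Du2].

The new ingredient is the belt, which has two useful properties. First, each move changes the boundary value problem at only one or a few nodes, with definite signs. Positive transition probabilities can therefore be found for every real $J$. Second, the belt condition can be summed exactly along the boundary. If $u$ is harmonic for the belt walk and $v$ is its discrete conjugate, then $v-Ju$ is constant on the left boundary, whatever its shape. The reflection angle consequently survives in the limit even when that boundary is fractal.

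## 2 Preliminaries

### 2.1 Hulls and SLE

A *hull* is a bounded, relatively closed set $K\subset\mathbb H$ such that $\mathbb H\setminus K$ is simply connected. Its *capacity* $\tau$ is defined by the expansion $g_K(w)=w+2\tau/w+\cdots$ of the normalized conformal map from $\mathbb H\setminus K$ onto $\mathbb H$. Capacities add under composition of these maps.

If $K$ lies in the disk of radius $r$ about $\xi\in\mathbb R$, then by [La1, §3.4],
$$\tau\le r^2/2,\qquad |g_K(w)-w|\le3r,\tag{2.1}$$
$$\Big|g_K(w)-w-\frac{2\tau}{w-\xi}\Big|\le\frac{C\tau r}{|w-\xi|^2}\qquad\text{if }|w-\xi|\ge2r.\tag{2.2}$$

Chordal $\mathrm{SLE}_\kappa$ is the flow $\partial_t\tilde g_t=2/(\tilde g_t-B(\kappa t))$, with $\tilde g_0(w)=w$. It is generated by a continuous path $\gamma$, and $\tilde K_t=\gamma[0,t]\cap\mathbb H$ when $\kappa\le4$ or $\kappa\ge8$ [RS, LSW].

For a state $(V,a)$, define $K$, $g$ and $W$ as in Section 1.4, and put
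$$Z:=g\circ\varphi-W.$$
This maps $D_V$ onto $\mathbb H$. It sends the midpoint of $a$ to $0$, the point $z_\infty$ to $\infty$, and the left sides into the negative real axis. For a node $y$, we write $Z(y)$ for the value at its center.

Given $R\ge1$, call a state *$R$-bounded* if $K\subset\{|w|\le R\}$ and $|W|\le R$. By (2.1), such a state satisfies $|Z-\varphi|\le4R$.

**Lemma 2.1 (Continuity).** *There is a function $\omega$, depending only on $D,\varphi,R$, with $\omega(\eta)\to0$ as $\eta\to0$, such that the following holds. In an $R$-bounded state, $Z$ maps each path in $\overline{D_V}$ of diameter at most $\eta$ to a set of spherical diameter at most $\omega(\eta)$.*

**Proof.** By (2.1), the maps $Z^{-1}$ form a normal family with nonconstant limits. Hence $D_V$ contains a disk of radius $c=c(D,\varphi,R)>0$ about $Z^{-1}(i)$. The Beurling estimate and Koebe's theorem [La1, Ch. 3] show that the Riemann map of $D_V$ onto the unit disk, based at this point, sends such a path to a set of diameter $O(\sqrt{\eta/c})$. ∎

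### 2.2 Digging

Consider a state at which the explorer has not stopped, and put $x:=x(a)$. Let $V'$ be the component of $x(b)$ in $V\setminus\{x\}$, with cells connected through common edges. The other components are called *pockets*. The sides of $V'$ which are edges of $x$ are called *new*.

**Lemma 2.2 (Digging).** *The set $V'$ is a polyomino. Its new sides are consecutive; list them counterclockwise as $e_1,\dots,e_d$. The side $e_0$ of $V'$ preceding $e_1$ is a left side of $(V,a)$.*

*Let $e^*$ be the side of $V$ following $e_0$ counterclockwise. If $J<0$, the belt walk of $(V,a)$ started at $e^*$ reaches $\{x,a\}$ before any other absorbing side and before any node of $V'$.*

**Proof.** A finite set of cells is a polyomino exactly when it and its complement are both connected through edges. The complement of $V'$ is connected, since $x$ is joined to the complement of $V$ across $a$, and every pocket is joined to $x$.

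Each maximal run of new sides is a crosscut of $D_V$ with $V'$ on one side and $x$ on the other. Two such runs would cut off disjoint parts of $D_V$, both containing $x$. So there is only one run. The other sides of $V'$ form an arc of $\partial D_V$ which contains $b$ but not $a$. This arc also contains both neighbors of $b$, because $x$ is more than $3\delta$ from $b$. Hence $e_0$ is a left side.

No pocket has both a left side and a right side. Otherwise it would separate $a$ from $b$, although these are joined through $x$ and $V'$. If $J<0$, the belt runs from $e^*$ toward $a$. Until it reaches $\{x,a\}$, the walk therefore stays on that arc and in the pockets adjoining it. ∎

### 2.3 An estimate for the observable

Let
$$\Phi(w):=\frac{\operatorname{Im}(w^p)}{\sin\pi p},\qquad w\in\mathbb H .$$
This is a positive harmonic function. It vanishes on the positive real axis and satisfies $\partial_2\Phi=J\,\partial_1\Phi$ on the negative real axis.

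**Proposition 2.3 (Observable estimate).** *There are numbers $\lambda_\delta>0$ with the following property. For every $R\ge1$ and every compact $Q\subset\mathbb H$,*
$$\sup\big|\lambda_\delta^{-1}M(y)-\Phi(Z(y))\big|\longrightarrow0\qquad(\delta\to0),$$
*where the supremum is over all $R$-bounded states and all their cells $y$ with $Z(y)\in Q$.*

It is essential that $\lambda_\delta$ does not depend on the state. The proof is postponed to Section 5.

## 3 The transition probabilities

A function on nodes is *harmonic* at a nonabsorbing node if the generator of the belt walk annihilates it there. Let $G(y,y')$ be the expected time that the belt walk from $y$ spends at the nonabsorbing node $y'$. Then $G(\cdot,y')/G(y',y')$ is the probability of visiting $y'$. Put $J^-:=\max(-J,0)$, and keep the notation of Lemma 2.2.

### 3.1 The case $\kappa>4$

Let $a^\ell$ and $a^r$ be the clockwise and counterclockwise neighbors of $a$. The three possible successors of $(V,a)$ are
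$$(V',e_1),\qquad(V,a^\ell),\qquad(V,a^r).$$
Denote their observables by $M^{\rm dig}$, $M^\ell$ and $M^r$. The explorer chooses among them with probabilities proportional to
$$\frac{G(x,x)}{M(x)},\qquad\frac{J^-\,G(a^\ell,a^\ell)}{M(a^\ell)},\qquad\frac1{M^r(a)},\tag{3.1}$$
respectively. The denominators are positive, since $b$ can be reached from each nonabsorbing node.

**Lemma 3.1 (Martingale property, $\kappa>4$).** *For every cell $y\in V'$, the expected value of the observable at $y$ after one step is $M(y)$.*

**Proof.** We claim that on the cells of $V'$,
$$
\begin{aligned}
M^{\rm dig}-M&=-M(x)\,G(\cdot,x)/G(x,x),\\
M^{\ell}-M&=-M(a^\ell)\,G(\cdot,a^\ell)/G(a^\ell,a^\ell),\\
M^{r}-M&=M^r(a)\,\big(G(\cdot,x)+J^-G(\cdot,a^\ell)\big).
\end{aligned}
$$
Multiplying these by the weights (3.1) and adding gives zero, which proves the lemma.

For the first identity, consider the probability that the belt walk of $(V,a)$ is absorbed at $b$ without visiting $x$. Restrict this function to the nodes of $V'$, with value $0$ on the new sides. It is harmonic for $(V',e_1)$. Only the equation at $e_0$ for $J<0$ needs comment, and it holds because the function vanishes at $e^*$, by Lemma 2.2. So the function equals $M^{\rm dig}$.

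The second identity holds because moving the mark to $a^\ell$ just makes that side absorbing.

For the third, note that $M^r-M$ is harmonic for $(V,a)$ and vanishes on all absorbing sides except $a$. It therefore equals $M^r(a)$ times the probability of absorption at $a$. The walk enters $a$ from $x$ at rate $1$ and from $a^\ell$ at rate $J^-$, which gives the formula. ∎

If $\kappa=8$, then $J=0$ and $M^r(a)=M^r(x)=M(x)/(1-G(x,x))$. The probability of digging is then $G(x,x)$. By Kirchhoff's formula, this is the probability that the edge from $x$ across $a$ belongs to the uniform spanning tree wired at the absorbing sides.

### 3.2 The case $\kappa<4$

The possible successors of $(V,a)$ are $(V',e_i)$ for $0\le i\le d$. We use the following notation.

- $h$ is the probability of absorption at $a$ in the state $(V,a)$.
- $h^i$ is the probability of absorption at $e_i$ in the state $(V',e_i)$.
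- For $1\le i\le d$, $\psi^i$ is the probability of absorption in $\{e_i,\dots,e_d\}$ in the state $(V',e_i)$. Also $\psi^{d+1}:=0$.
- $G'$ is the Green's function of $(V',e_1)$.

Set
$$c_0:=J^-\big(h(e^*)-h(x)\big)G'(e_0,e_0),\qquad c_i:=h(x)\big(1-\psi^{i+1}(e_i)\big)\quad(1\le i\le d).$$
The explorer moves to $(V',e_i)$ with probability
$$c_i\,h^i(x(b))\big/h(x(b)).\tag{3.2}$$

**Lemma 3.2 (Martingale property, $\kappa<4$).** *The numbers (3.2) form a probability distribution. For every cell $y\in V'$, the expected value of the observable at $y$ after one step is $M(y)$.*

**Proof.** It suffices to show that $c_i\ge0$ and that $h=\sum_ic_ih^i$ on the cells of $V'$. Clearly $c_i\ge0$ for $i\ge1$. If $J<0$, Lemma 2.2 shows that $h(e^*)$ is a convex combination of $h(a)=1$ and $h(x)$. Hence $c_0\ge0$.

Restrict $h$ to the nodes of $V'$, giving it the value $h(x)$ on the new sides. This function is harmonic for $(V',e_1)$ except possibly at $e_0$. There the generator gives $-J^-(h(e^*)-h(x))$. Since $G'(\cdot,e_0)=G'(e_0,e_0)h^0$, we get
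$$h=h(x)\psi^1+c_0h^0.$$

For $1\le i\le d$, the difference $\psi^i-\psi^{i+1}$ is harmonic for $(V',e_i)$ and vanishes on every absorbing side except $e_i$. It thus equals $(1-\psi^{i+1}(e_i))h^i$. Summing over $i$ gives $h(x)\psi^1=\sum_{i\ge1}c_ih^i$. ∎

In both cases, each step digs with positive probability. As there are finitely many states, the explorer almost surely stops.

## 4 Convergence to SLE

Write $Z_n$ and $M_n$ for the map and the observable of the $n$th state, and $\mathcal F_n$ for the natural filtration.

### 4.1 The steps are small

**Lemma 4.1 (Small steps).** *Given $R$, there are numbers $\epsilon_\delta\to0$ such that the following holds for small $\delta$. If the $n$th state is $R$-bounded, the explorer does not stop there, and*
$$t_{n+1}-t_n\le\epsilon_\delta^2,\qquad|W_{n+1}-W_n|\le4\epsilon_\delta.$$
*Moreover, every $w\in\mathbb H\setminus K_n$ with $|g_n(w)-W_n|\ge2\epsilon_\delta$ lies outside $K_{n+1}$ and satisfies*
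$$g_{n+1}(w)-g_n(w)=\frac{2(t_{n+1}-t_n)}{g_n(w)-W_n}\Big(1+O\Big(\frac{\epsilon_\delta}{|g_n(w)-W_n|}\Big)\Big).\tag{4.1}$$

*Given $T,R'\ge1$, the following also holds for small $\delta$. If $t_n\le T$ and $|W_j|\le R'$ for all $j\le n$, then the $n$th state is $(R'+4T+2)$-bounded.*

**Proof.** At the midpoint of $a_n$ we have $|\varphi|\le4R$, so the mark is far from $b$.

The cell $x(a_n)$ and all possible next marks form a connected set of diameter $O(\delta)$. By Lemma 2.1, its image under $Z_n$ lies within $\epsilon_\delta$ of $0$. The region removed by digging is cut off from $z_\infty$ by edges of $x(a_n)$, so its image also lies in that disk. Now apply (2.1) and (2.2) to the hull $g_n(K_{n+1}\setminus K_n)$.

For the last assertion, take $|w|>R'+4T+2$. Induction on $j\le n$, using (4.1), shows that $w\notin K_j$ and $|g_j(w)-w|\le4t_j$. ∎

### 4.2 The central argument

**Proposition 4.2 (The key estimate).** *Fix $T,R'\ge1$. For every sufficiently small $\eta>0$ there is $\delta_0=\delta_0(\eta,T,R')$ such that the following holds for $\delta<\delta_0$.*

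*Let $k$ be a stopping time with $t_k\le T$ and $|W_j|\le R'$ for $j\le k$. Let $m$ be the first $n>k$ with $|W_n-W_k|\ge\eta$ or $t_n-t_k\ge\eta^2$. Then $m$ occurs before the explorer stops. The increments $\xi:=W_m-W_k$ and $\tau:=t_m-t_k$ satisfy $|\xi|\le2\eta$, $\tau\le2\eta^2$, and*
$$\mathbf E[\xi\mid\mathcal F_k]=O(\eta^3),\qquad\mathbf E[\xi^2-\kappa\tau\mid\mathcal F_k]=O(\eta^3).\tag{4.2}$$
*The implicit constants depend only on $\kappa$.*

**Proof.** By Lemma 4.1, all states up to step $m$ are $R$-bounded for some $R=R(T,R')$. The same lemma gives the assertions preceding (4.2).

Let $\zeta$ be $e^{i\pi/4}$ or $2e^{i\pi/4}$. By Lemma 2.1, we can choose a cell $y$, depending on $\mathcal F_k$, with $Z_k(y)=\zeta+O(\eta^3)$. By Lemma 4.1, this cell is not removed up to step $m$, whichever moves are made. Also $Z_n(y)=\zeta+O(\eta)$ for $k\le n\le m$. Summing (4.1) gives
$$Z_m(y)=\zeta-\xi+2\tau/\zeta+O(\eta^3).$$
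Since $p-1=-4/\kappa$, Taylor's formula yields
$$Z_m(y)^p-Z_k(y)^p=-p\,\zeta^{p-1}\xi-\frac{2p}\kappa\,\zeta^{p-2}\,(\xi^2-\kappa\tau)+O(\eta^3).$$

By Lemma 3.1 or 3.2 and optional stopping, $\mathbf E[M_m(y)\mid\mathcal F_k]=M_k(y)$. For small $\delta$, Proposition 2.3 allows us to replace $\lambda_\delta^{-1}M$ by $\Phi\circ Z$ on both sides, with error at most $\eta^3$. Therefore
$$\operatorname{Im}(\zeta^{p-1})\,\mathbf E[\xi\mid\mathcal F_k]+\frac2\kappa\operatorname{Im}(\zeta^{p-2})\,\mathbf E[\xi^2-\kappa\tau\mid\mathcal F_k]=O(\eta^3).$$
Both coefficients are nonzero because $|p|<1$. Their ratio changes by a factor of $2$ between the two choices of $\zeta$. The two equations are thus linearly independent, and (4.2) follows. ∎

### 4.3 Identifying the driving process

**Proof of Theorem 1.1.** The argument is that of [LSW, §3.3]. We may assume $T\ge1$. Fix a large $R'$ and a small $\eta$.

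Put $m_0:=0$, and let $m_{j+1}$ be the time $m$ of Proposition 4.2 for $k=m_j$. Continue until the first index $\sigma$ for which $t_{m_\sigma}>T$ or $\max_{n\le m_\sigma}|W_n|>R'$. Denote the successive increments by $\xi_j$ and $\tau_j$.

By definition, $\xi_j^2+\tau_j\ge\eta^2$. Together with (4.2), this gives $\mathbf E[\tau_j\mid\mathcal F_{m_j}]\ge c\eta^2$ for $j<\sigma$. Since $t_{m_\sigma}\le T+1$, it follows that
$$\mathbf E\,\sigma\le C(T+1)\eta^{-2}.\tag{4.3}$$

Consider the martingale
$$Y_j:=\sum_{i<j\wedge\sigma}\big(\xi_i-\mathbf E[\xi_i\mid\mathcal F_{m_i}]\big).$$
Its increments are at most $4\eta$ in absolute value. Skorokhod embedding [HH, Theorem A.1] provides a Brownian motion $B$ and stopping times $0=s_0\le s_1\le\cdots$ with $B(s_j)=Y_j$. Given the past, $s_{j+1}-s_j$ has mean equal to the conditional variance of $\xi_j$, and second moment $O(\eta^4)$.

By (4.2), the increments of $s_j-\kappa t_{m_j}$ then have conditional mean $O(\eta^3)$ and conditional second moment $O(\eta^4)$. Doob's inequality and (4.3) give
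$$\mathbf E\max_{j\le\sigma}|s_j-\kappa t_{m_j}|\le C_T\,\eta,\qquad\mathbf E\max_{j\le\sigma}|Y_j-(W_{m_j}-W_0)|\le C_T\,\eta.$$

Between $m_j$ and $m_{j+1}$, the quantities $W_n$ and $t_n$ change by at most $2\eta$ and $2\eta^2$. Also $W_0\to0$. By the uniform continuity of $B$ on compact intervals, $\max_{n\le m_\sigma}|W_n-B(\kappa t_n)|$ tends to zero in probability when first $\delta\to0$ and then $\eta\to0$.

On the event that $|B|<R'-1$ throughout $[0,\kappa(T+1)]$, we therefore have $t_{m_\sigma}>T$, except with vanishing probability. Letting $R'\to\infty$ and using Lemma 4.1 for the gaps $t_{n+1}-t_n$ completes the proof. ∎

### 4.4 Consequences

**Proof of Corollary 1.2.** By Theorem 1.1 and Skorokhod's representation theorem, we may assume that (1.1) holds almost surely for every $T$, with the same $B$.

Let $Q\subset\mathbb H\setminus\tilde K_t$ be compact. Then $|\tilde g_s(w)-B(\kappa s)|$ is bounded below for $s\le t$ and $w\in Q$. Comparing (4.1) with Loewner's equation and applying Gronwall's lemma, we find that $Q\cap K_{n(t)}=\emptyset$ for small $\delta$, and that $g_{n(t)}\to\tilde g_t$ uniformly on $Q$.

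As $\tilde g_t$ maps onto $\mathbb H$, the inverse maps converge locally uniformly on $\mathbb H$. The kernel theorem [Po, Theorem 1.8] now gives part 1.

Suppose $\kappa<4$ or $\kappa\ge8$, so that $\tilde K_t=\gamma[0,t]\cap\mathbb H$. By part 1, the dug cells eventually avoid any compact subset of $D\setminus\varphi^{-1}(\gamma[0,t])$.

Conversely, let $s\le t$ with $\gamma(s)\in\mathbb H$. This point is on the boundary of $\mathbb H\setminus\tilde K_s$. By Carathéodory convergence, each of its neighborhoods meets the boundary of $\mathbb H\setminus K_{n(s)}$ for small $\delta$. Inside $D$, the boundary of $D_{V_{n(s)}}$ consists of edges of dug cells. Compactness of $\gamma[0,t]$ gives part 2. ∎

## 5 Random walk estimates

It remains to prove Proposition 2.3, which we do by compactness. Take a sequence $\delta\to0$ and an $R$-bounded state for each $\delta$. The index is omitted from the notation.

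Put $f:=Z^{-1}$. After passing to a subsequence, we may assume that $W$ converges, that $g$ converges locally uniformly on $\{|w|>R\}$, and that $f$ converges locally uniformly on $\mathbb H$ to a conformal map $f_*$ into $D$.

Let $y_*$ be a cell containing $f(i)$, and set $u:=M/M(y_*)$. The *source* is $b$ if $\kappa>4$, and $a$ if $\kappa<4$. Thus $u$ is nonnegative and harmonic, and vanishes on all absorbing sides other than the source. Constants below may depend on the sequence and on $\rho$, but not on $\delta$.

We use the standard interior estimates for discrete harmonic functions [La3, §1.7]. Nonnegative ones satisfy Harnack's inequality. Locally bounded sequences have subsequences converging locally uniformly, with their discrete derivatives, to harmonic functions.

### 5.1 Preliminary lemmas

**Lemma 5.1 (Bounds up to the boundary).** *For every $\rho>1$ and all small $\delta$, we have $u\le C$ on the nodes with $|Z|\le\rho$ if $\kappa>4$, and on the nodes with $|Z|\ge1/\rho$ if $\kappa<4$.*

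**Proof.** Let $y$ be such a node, with $u(y)>0$. There is a path $\Pi$ of possible jumps from $y$ to the source along which $u\ge u(y)$. Indeed, otherwise choose a node maximizing $u$ among those reachable from $y$ within $\{u\ge u(y)\}$. By harmonicity, $u$ has the same value at every node to which this node can jump. Iterating, we reach an absorbing side other than the source at which $u>0$, which is impossible.

Let $\mathcal A:=\{r<|Z|<2r\}$, where $r=2\rho$ if $\kappa>4$, and $r=1/(4\rho)$ if $\kappa<4$. This region lies between $y$ and the source. Let $y_0$ be a cell containing $f(3ri/2)$. Run simple random walk on the cells from $y_0$ until it first reaches a side.

We claim that with probability at least $c>0$, the walk stays in $\mathcal A$ and ends at a left side, and that the same holds with "right" in place of "left". Let $\xi=-3r/2$ in the first case and $\xi=3r/2$ in the second.

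Since $f_*$ has an image of finite area, $\epsilon|f_*'(\xi+i\epsilon)|\to0$ as $\epsilon\to0$. Given $\eta>0$, Koebe's theorem therefore lets us fix a small $\epsilon$ such that $f(\xi+i\epsilon)$ is within $\eta$ of $\partial D_V$ for all small $\delta$. By Donsker's theorem, the walk has probability bounded below of following a fixed path in the interior of $\mathcal A$ into a fixed small disk about $f_*(\xi+i\epsilon)$.

From there, with probability bounded below, an unstopped walk surrounds the disk of radius $2\eta$ about its starting point before moving a distance $4\eta$. The complement of $D_V$ is connected and unbounded, so our walk must then have reached a side. If $\eta$ is small, Lemma 2.1 keeps $Z$ close to $\xi$ during this last stretch. This proves the claim.

Now take two independent walks from $y_0$. With probability at least $c^2$, their union contains a crosscut in $\mathcal A$ from a left side to a right side. The graph of possible jumps is planar, with the belt drawn along $\partial D_V$. So $\Pi$ shares a node with this crosscut.

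A single walk therefore meets $\Pi$ with probability at least $c^2/2$. Optional stopping gives $u(y_0)\ge c^2u(y)/2$. Finally, $u(y_0)\le C$ by Harnack's inequality. ∎

Write $y\sim y'$ if $y,y'$ are adjacent cells, or a cell and one of its sides. For a function $\theta$ on nodes, put
$$\mathcal E(\theta):=\sum_{y\sim y'}(\theta(y)-\theta(y'))^2,$$
with each pair counted once.

**Lemma 5.2 (Energy bound).** *For every $\rho>1$, the contribution to $\mathcal E(u)$ of the pairs in $\{1/\rho\le|Z|\le\rho\}$ is bounded as $\delta\to0$.*

**Proof.** Choose a smooth unimodal function $\chi:(0,\infty)\to[0,1]$ with compact support that equals $1$ on $[1/(2\rho),2\rho]$. For each node $y$, let $\zeta(y)$ be the average of $\chi(|Z|)$ over the cell or side $y$.

On a square, the difference between the average of a function over the square and its average over one edge is at most a universal constant times the $L^2$ norm of its gradient. Conformal invariance of the Dirichlet integral therefore gives $\mathcal E(\zeta)\le C$.

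By Lemma 2.1, for small $\delta$ the function $\zeta$ equals $1$ on the nodes in question and vanishes near $a$ and $b$. Since $|Z|$ is monotone along the left boundary, $\zeta^2$ has total variation at most $2$ along the belt. By Lemma 5.1, $u\le C_1$ on the support of $\zeta$ and on its neighbors.

The function $\zeta^2u$ vanishes on all absorbing sides. Multiply the harmonicity equation by this function and sum over the nonabsorbing nodes. Using
$$(u-u')(\zeta^2u-\zeta'^2u')=(\zeta u-\zeta'u')^2-uu'(\zeta-\zeta')^2,$$
we obtain
$$\mathcal E(\zeta u)+|J|\sum_{s\text{ left}}\zeta(s)^2u(s)\big(u(s)-u(s^+)\big)\le C_1^2\,\mathcal E(\zeta).$$
Summation by parts shows that the sum over $s$ is at least
$$\tfrac12\sum_s\zeta(s)^2\big(u(s)^2-u(s^+)^2\big)=\tfrac12\sum_s\big(\zeta(s^+)^2-\zeta(s)^2\big)u(s^+)^2\ge-C_1^2 .$$
Hence $\mathcal E(\zeta u)\le C$. ∎

### 5.2 Oblique boundary conditions

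**Lemma 5.3 (Shape of the limit).** *For every compact $Q\subset\mathbb H$, we have $u(y)-\Phi(Z(y))/\Phi(i)\to0$ uniformly over cells with $Z(y)\in Q$.*

**Proof.** We first define two functions on the corners of the cells.

The first is the discrete conjugate $v$. Its increment along an oriented edge of a cell is the value of $u$ on the left of the edge minus the value on the right. If the edge is a side $s$, the value outside $V$ is taken to be $u(s)$. Harmonicity at a cell says that the increments around that cell sum to zero. Since $D_V$ is simply connected, $v$ is well defined up to an additive constant.

The second function is $\bar u$. At an interior corner, it is the value of $u$ at any one of the four adjacent cells. At a boundary corner, it is the value of $u$ at the side beginning there, with the boundary oriented in the direction of the belt.

Harmonicity at a left side $s$ reads
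$$u(x(s))-u(s)=|J|\big(u(s)-u(s^+)\big).$$
The left-hand side is the counterclockwise increment of $v$ along $s$. For either sign of $J$, the right-hand side is $J$ times the counterclockwise increment of $\bar u$. So we may choose the additive constant in $v$ such that $v=J\bar u$ at both ends of every left side.

Extend $v$ and $\bar u$ bilinearly to each cell. Then
$$v-J\bar u=0\ \text{ on the left sides},\qquad\bar u=0\ \text{ on the right sides},\tag{5.1}$$
except possibly on the two extreme right sides.

On each cell, the Dirichlet integrals of $v$ and $\bar u$ are bounded by a constant times the terms of $\mathcal E(u)$ from nodes touching that cell. By Lemmas 2.1 and 5.2 and conformal invariance, $v\circ f$ and $\bar u\circ f$ thus have bounded Dirichlet integrals on each half-annulus $\mathbb H\cap\{1/\rho<|w|<\rho\}$. By (5.1) and the Poincaré inequality, they are bounded in $H^1$ there.

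Pass to a subsequence along which they converge weakly in $H^1$ on every half-annulus, with limits $v_*$ and $u_*$. Taking traces in (5.1) gives
$$u_*=0\ \text{ on }(0,\infty),\qquad v_*=Ju_*\ \text{ on }(-\infty,0).$$
By Lemma 5.1 and the interior estimates, we may also assume locally uniform convergence in $\mathbb H$, including the discrete derivatives. The discrete Cauchy–Riemann equations then show that $F:=v_*+iu_*$ is holomorphic. Moreover, $u_*\ge0$ and $u_*(i)=1$.

A harmonic $H^1$ function with zero trace on a segment extends by reflection. Hence $F$ extends analytically across $\mathbb R\setminus\{0\}$. It is real on the positive axis. On the negative axis it is a real multiple of $J+i=e^{i\pi p}/\sin\pi p$. Consequently $w^{-p}F(w)$ is real on $\mathbb R\setminus\{0\}$, and it extends to a Laurent series $\sum_kq_kw^k$ on $\mathbb C\setminus\{0\}$ with real coefficients.

Since $\operatorname{Im}F\ge0$, the Schwarz–Pick lemma gives $|F(w)|\le C(1+|w|^2)/\operatorname{Im}w$. On the circle $|w|=r$ we have $|w^2-r^2|=2r|\operatorname{Im}w|$. Cauchy's estimate for $(w^2-r^2)\sum_kq_kw^k$ therefore yields
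$$|q_{k-2}-r^2q_k|\le C\,r^{1-p-k}(1+r^2)\qquad(r>0).$$
Letting $r\to\infty$ and $r\to0$, we find that $q_k=0$ unless $|p+k|\le1$. Thus
$$F(w)=q\,w^p+q'\,w^{p'},\qquad p':=p-\operatorname{sgn}p,$$
with $q,q'$ real.

The exponents $p$ and $p'$ have opposite signs. By Lemma 5.1, $u_*$ is bounded near $0$ when $p>0$, and near $\infty$ when $p<0$. In both cases $q'=0$, so $u_*=\Phi/\Phi(i)$. The limit does not depend on the subsequence, and the lemma follows. ∎

### 5.3 The normalization

**Proof of Proposition 2.3.** Put $\lambda:=M(y_*)/\Phi(i)$. Let $M^0$ be the observable of the initial state $(V_0,a_0)$, and let $\lambda_\delta$ be the corresponding value of $\lambda$. The lemmas above also apply to the initial states, for which $Z\to\varphi$. By Lemma 5.3, it suffices to show that $\lambda/\lambda_\delta\to1$.

Pass to a subsequence such that $\lambda/(\lambda+\lambda_\delta)\to\alpha\in[0,1]$. We must prove that $\alpha=1/2$.

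In the region $\{|\varphi|>5R\}$, the two states have the same nodes and the same belt walk. There the function
$$\theta:=\frac{M-M^0}{\lambda+\lambda_\delta}$$
is harmonic and vanishes on all absorbing sides, including $b$. By Lemma 5.3, it converges locally uniformly in the interior of this region to
$$\theta_*:=\alpha\,\Phi\circ Z_*-(1-\alpha)\,\Phi\circ\varphi,$$
where $Z_*:=\lim Z$.

As a function of $\varphi$, the quantity $\log(Z_*/\varphi)$ is analytic at $\infty$, vanishes there, and is real on the real axis. Hence $|Z_*|/|\varphi|\to1$ and $\arg Z_*/\arg\varphi\to1$ as $z\to z_\infty$. It follows that
$$\frac{\Phi(Z_*(z))}{\Phi(\varphi(z))}\longrightarrow1\qquad(z\to z_\infty,\ z\in D).\tag{5.2}$$

*The case $\kappa>4$.* By Lemma 5.1, $\theta$ is bounded on the nodes with $5R<|\varphi|\le6R$. The maximum principle extends this bound to $\{|\varphi|>6R\}$. Thus $\theta_*$ is bounded near $z_\infty$. But $\Phi(ir)\to\infty$ as $r\to\infty$, since $p>0$. So (5.2) forces $\alpha=1/2$.

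*The case $\kappa<4$.* Here $M(x(b))=M^0(x(b))=1$, so $\theta(x(b))=0$. Suppose $\alpha\ne1/2$. After changing the sign of $\theta$ if necessary, (5.2) gives $\theta_*\ge c\,\Phi\circ\varphi$ near $z_\infty$.

Choose $\epsilon>0$ so small that, within distance $4\epsilon$ of $z_\infty$, this inequality holds, $|\varphi|>5R$, and $\partial D$ is straight. We construct a crosscut around $b$ on which $\theta>0$. It consists of two columns of cells of height $\epsilon$, perpendicular to $\partial D$, joined by a row. On the row, $\theta>0$ for small $\delta$ by interior convergence.

Place the right column at distance $\epsilon$ from $z_\infty$. Near its foot, $\theta$ is bounded by Lemma 5.1. Regard the absorbing sides there as a row of cells just outside $D$, and extend $\theta$ by odd reflection in that row. The interior estimates show that the discrete normal derivative of $\theta$ converges uniformly near the foot to that of $\theta_*$, which is positive. Together with interior convergence, this shows that $\theta>0$ on the cells of this column.

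On the left, there are of order $\epsilon/\delta$ columns at distances between $\epsilon$ and $2\epsilon$ from $z_\infty$. Include in each the left side at its foot. By Lemma 5.2, the squared increments of $\theta$ along one of these columns sum to at most $C\delta$, where $C$ may depend on $\epsilon$.

By the Cauchy–Schwarz inequality, $\theta$ varies by at most $C\sqrt\eta$ on the part of that column within distance $\eta$ of $\partial D$. The function $\Phi\circ\varphi$ is bounded below in the region covered by these columns. Taking $\eta$ small and using interior convergence again, we get $\theta>0$ on the whole column, including its foot.

Run the belt walk from $x(b)$. It cannot leave the region enclosed by the crosscut without visiting the crosscut, and it visits the crosscut with positive probability. If it is absorbed first, it stops at a node where $\theta=0$. Hence $\theta(x(b))>0$, a contradiction. So $\alpha=1/2$ in this case too. ∎

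## 6 Further questions

Three questions are left open.

The first is whether the path traced by the mark converges to the SLE path in the uniform metric modulo reparameterization. This would require excluding long excursions into narrow fjords, which the Loewner description does not detect.

The second concerns $\kappa<2$. There $p<-1$, so $\operatorname{Im}w^p$ changes sign in $\mathbb H$ and cannot be a limit of absorption probabilities. One might try signed sources on several consecutive sides, but Lemmas 3.2 and 5.1 would need new proofs.

The third is whether a Gibbs measure with local weights, such as those proposed in [KMSW1], admits an observable whose boundary condition can be summed exactly, as in (5.1).
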